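\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\civ}{\stackrel{v}{\longrightarrow}}
\newcommand{\vep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}

\title{Poisson partitions and the spectral law of sparse random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the limiting eigenvalue distribution of an $n\times n$ matrix with independent Bernoulli$(d/n)$ entries, $d>1$. We prove that its support is the whole disc of radius $\sqrt d$, which answers a question left open by Coste and Zhu. More precisely, apart from an atom at the origin the distribution has a density, and this density is locally bounded away from zero and infinity in the punctured open disc. We also identify the mass of the atom and the mass near the edge.
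\end{abstract}

\section{Introduction}

According to the circular law, the rescaled eigenvalues of a large matrix with iid entries of finite variance fill a disc uniformly, see Tao and Vu~\cite{TV}. The law persists for sparse matrices as long as the mean number of nonzero entries in a row tends to infinity, see Rudelson and Tikhomirov~\cite{RT}. When this number is a constant $d$, as for the adjacency matrix of a directed Erd\H os--R\'enyi graph, the limit is a different distribution $\mu_d$, and for $d>1$ no formula for it is known. The purpose of this article is to determine its support and its Lebesgue decomposition.

The argument only needs the rows and columns to resemble Poisson processes. So let $A_n$ be an $n\times n$ matrix whose entries are iid copies of a complex random variable $a^{(n)}$, and assume that
\begin{equation}\label{e:hyp1}
 nP\big(|a^{(n)}|^2\in\,\cdot\,\big)\civ \Pi(\,\cdot\,)\,,
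\end{equation}
vaguely on $(0,\infty]$, for a measure $\Pi$ concentrated on $(0,\infty)$. Assume also that
\begin{equation}\label{e:hyp2}
 \lim_{\vep\to0}\limsup_{n\to\infty}\, nE\big[|a^{(n)}|^2;\,|a^{(n)}|\le\vep\big]=0\,,
 \qquad 0<\int\log(1+w)\,\Pi(dw)<\infty\,.
\end{equation}
Bernoulli$(d/n)$ entries give $\Pi=d\,\delta_1$. Suitably scaled regularly varying entries with index $2\alpha\in(0,2)$ give $\Pi(w,\infty)=w^{-\alpha}$.

For $z\in\C$ and $\eta>0$ put
$$
 \ell_n(z,\eta)=\frac1n\,E\log\det\big(\eta^2+(A_n-z)(A_n-z)^*\big)\,.
$$
We call a rotation invariant probability measure $\mu$ on $\C$ with $\int\log(1+|\lambda|)\,\mu(d\lambda)<\infty$ the \emph{Girko limit} of $(A_n)$ if
\begin{equation}\label{e:Girko}
 \int\log|z-\lambda|^2\,\mu(d\lambda)=\lim_{\eta\to0}\lim_{n\to\infty}\ell_n(z,\eta)
 \quad\mbox{for almost every } z\,.
\end{equation}
This is the formula produced by Girko's Hermitization method, for which we refer to Bordenave and Chafa\"\i~\cite{BC}. The following theorem is proved by that method in~\cite{SSS}.

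\begin{theorem}\label{thm_SSS} (Sah--Sahasrabudhe--Sawhney)
Suppose that the entries of $A_n$ are iid Bernoulli$(d/n)$. Then the empirical distribution of its eigenvalues converges weakly, in probability, to a deterministic measure $\mu_d$, which is the Girko limit of $(A_n)$.
\end{theorem}

The right hand side of \eqref{e:Girko} is usually written as $\int\log s^2\,\nu_z(ds)$, where $\nu_z$ is the limiting distribution of the singular values of $A_n-z$ and depends only on $|z|$. In theorem~\ref{thm_SSS} the two forms agree, because the mean squared singular value has bounded expectation.

Let $d>1$. Coste~\cite{Co}, following Bordenave et al.~\cite{BCN}, proved that for every $\vep>0$ the two eigenvalues of largest modulus satisfy
\begin{equation}\label{e:Coste}
 P\big(|\lambda_1-d|\le\vep,\ |\lambda_2|\le\sqrt d+\vep\big)\to1\,.
\end{equation}
Coste and Zhu~\cite{CZ} recently showed that the outer radius of the support of $\mu_d$ is exactly $\sqrt d$. A second eigenvalue lower bound for the directed configuration model is given by Bordenave and Zhu~\cite{BZ}. Coste and Zhu leave open whether every smaller radius occurs in the support. As they point out, their theorem is compatible with $\mu_d$ being a mixture of an atom at zero and the uniform distribution on the outer circle.

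We show that the support is the whole disc and that $\mu_d$ is absolutely continuous off the origin, with two-sided bounds on the density. We are not aware of an earlier proof of either statement for any $d>1$. For comparison, the limit for undirected Erd\H os--R\'enyi graphs has a dense set of atoms, see Salez~\cite{Sa15}, while for regular digraphs it is the explicit oriented Kesten--McKay law, see He and Huang~\cite{HH}.

Our approach has a parallel in Basrak~\cite{Ba}. The Dynkin--Lamperti theorem concerns one number, the relative age of a renewal process. Basrak views the age as one part of a random partition whose other parts are the normalized steps, and studies that partition through the Poisson process of steps. We treat the radial distribution function of $\mu$ in the same way. After regularization it is the mean of one part of a random partition built from Poisson points. Its derivative dominates a quadratic form in all the parts, and the Poisson structure lets us bound this form from below in two ways. One gives the upper bound on the density, and the other gives the lower bound. What we share with~\cite{Ba} is this point of view; its limit theorems are not needed.

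Section~\ref{Sec:PP} introduces the partition, relates it to the Pitman--Yor distribution, and proves the two bounds for a general measure $\Pi$. Section~\ref{Sec:main} deduces the structure of the spectral law and its consequences for the matrices $A_n$. The link between the partition and the determinants, which follows standard lines, and two auxiliary estimates are proved in the Appendix.

\section{Point processes and random partitions}\label{Sec:PP}

If the points of a Poisson process on $(0,\infty)$ have a finite and positive sum, then dividing them by this sum gives a random partition of the unit mass. When the mean measure has tail $cx^{-\alpha}$, $\alpha\in(0,1)$, the ranked parts have the Pitman--Yor distribution with parameter $\alpha$, see Pitman and Yor~\cite{PY}. This is the limit obtained in~\cite{Ba}. Since the work of Perman, Pitman and Yor~\cite{PPY}, the basic tool for such partitions has been the Palm formula. It says that a Poisson process $N=\sum_i\delta_{\zeta_i}$ with mean measure $\Lambda$, on any measurable space, satisfies
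\begin{equation}\label{e:Palm}
 E\sum_i\Phi(\zeta_i,N-\delta_{\zeta_i})=\int E\,\Phi(\zeta,N)\,\Lambda(d\zeta)
\end{equation}
for all measurable $\Phi\ge0$. This identity and those derived from it extend to signed $\Phi$ whenever one side converges absolutely.

Our Poisson points come from a random rooted tree. Every vertex $v$ has two families of children, $\cX(v)$ and $\cY(v)$, and the edge leading to a child $c$ carries a weight $w_c$. The weights in each family form a Poisson process with mean measure $\Pi$, and all these processes are independent. By \eqref{e:hyp2}, the total weight $W$ of a family satisfies
\begin{equation}\label{e:logW}
 E\log(1+W)\le\int\log(1+w)\,\Pi(dw)<\infty\,.
\end{equation}
For $r,\eta>0$ consider the equations
\begin{equation}\label{e:rec}
 X_v=\eta+\sum_{c\in\cX(v)}w_ch_c\,,\qquad
 Y_v=\eta+\sum_{c\in\cY(v)}w_ch_c\,,\qquad
 h_v=\frac1{Y_v+r^2/X_v}\,.
\end{equation}
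These are the cavity equations of Rogers and P\'erez Castillo~\cite{RP}, see also Metz et al.~\cite{MNR} and, for a rigorous treatment of heavy tailed entries, Bordenave et al.~\cite{BCC}. At the root we write $X,Y,h$. Throughout, $t=\log r^2$, and a dot denotes the derivative in $t$. Put
$$
 \kappa_\eta(t)=E\,\frac{r^2}{r^2+XY}\,.
$$
The proof of the next theorem is given in the Appendix.

\begin{theorem}\label{thm_tree}
Assume \eqref{e:hyp1} and \eqref{e:hyp2}, and fix $\eta>0$.

(i) For each $r>0$, the equations \eqref{e:rec} a.s.\ have a unique solution with all $h_v\in[0,1/\eta]$. Each $h_v$ is the same measurable function of the tree of descendants of $v$. It has a version which is positive and smooth in $r$, and satisfies $|\dot h_v|\le rh_v/(2\eta)$.

(ii) For all real $\theta$ and $t_1<t_2$, as $n\to\infty$,
$$
 \ell_n\big(e^{t_2/2+\im\theta},\eta\big)-\ell_n\big(e^{t_1/2+\im\theta},\eta\big)\to\int_{t_1}^{t_2}\kappa_\eta(t)\,dt\,.
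$$
\end{theorem}

In particular $X$ and $Y$ are iid as random functions of $r$. Number the children in the first family of the root by $i=1,2,\ldots$; there may be finitely many or none. The pairs $(w_i,h_i)$ form a Poisson process, independent of $Y$, whose marks $h_i$ are iid copies of the function $h$. Introduce the steps
$$
 \xi_*=\eta\,,\qquad \xi_0=r^2/Y\,,\qquad \xi_i=w_ih_i\quad(i\ge1)\,.
$$
Their sum is $S=X+r^2/Y$, and the partition we study is
\begin{equation}\label{e:partition}
 p_i=\xi_i/S\,,\qquad i\in\{*,0,1,2,\ldots\}\,.
\end{equation}
Conditions such as $i\ge0$ always exclude the index $*$, while $i\neq 0$ includes it. Note that $p_0=r^2/(r^2+XY)$, so $\kappa_\eta=Ep_0$. If $\Pi(w,\infty)=w^{-\alpha}$, the steps $\xi_i$, $i\ge1$, form a Poisson process with mean measure $(Eh^\alpha)\Pi$. Their ranked relative sizes then have the Pitman--Yor distribution for all $r$ and $\eta$.

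The partition has a symmetry which we use twice. Put $g=1/S$ and
$$
 w_0=r^2\,,\qquad \hat g_0=h\,,\qquad \hat g_i=h_i(1-p_i)\quad (i\ge1)\,.
$$

\begin{lemma}\label{lem_sym}
For all $i\ge0$ we have
\begin{equation}\label{e:product}
 p_i(1-p_i)=w_i\,g\,\hat g_i\,.
\end{equation}
Moreover, for every measurable functional $\Phi\ge0$ of two functions of $r$,
\begin{equation}\label{e:sym}
 E\,\Phi(p_0,\hat g_0)=E\,\Phi(p_0,g)\,,\qquad
 E\sum_{i\ge1}\Phi(p_i,\hat g_i)=E\sum_{i\ge1}\Phi(p_i,g)\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $g=Y/(r^2+XY)$ and $h=X/(r^2+XY)$, the identity \eqref{e:product} holds for $i=0$. Exchanging $X$ and $Y$ preserves $p_0$ and exchanges $g$ and $h$, which gives the first part of \eqref{e:sym}. For $i\ge1$ let $g_i=1/(S-\xi_i)$. Then
$$
 p_i=\frac{w_ih_ig_i}{1+w_ih_ig_i}\,,\qquad g=g_i(1-p_i)\,,
$$
and \eqref{e:product} follows. By \eqref{e:Palm}, the mean measure of the points $(w_i,h_i,g_i)$ is the product of $\Pi$, the law of $h$ and the law of $g$. The last two laws coincide, so we may exchange $h_i$ and $g_i$. This preserves $p_i$ and turns $g$ into $\hat g_i$.
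\end{proof}

Denote by $\beta_i=\dot\xi_i/\xi_i$ the rate at which the $i$th step changes, and let $x=\dot X/X$, $y=\dot Y/Y$ and $u=\dot h/h$. Then $\beta_*=0$, $\beta_0=1-y$, and $\beta_i=\dot h_i/h_i$ for $i\ge1$. Differentiating \eqref{e:rec} and \eqref{e:partition} gives
\begin{equation}\label{e:derivs}
 x=\frac1X\sum_{i\ne0}\xi_i\beta_i\,,\qquad
 u=-y-p_0(1-x-y)\,,\qquad
 \dot p_i=p_i\sum_jp_j(\beta_i-\beta_j)\,.
\end{equation}
By theorem~\ref{thm_tree}, $|\beta_i|\le B=1+r/(2\eta)$ for all $i$, and hence $|\dot p_i|\le 2Bp_i(1-p_i)$. This justifies differentiation under sums and expectations, here and below.

Write $X_{(i)}=X-\xi_i$ for $i\ge1$, and $X_{(*)}=X$. Thus the step $\eta$ is treated as dust, from which a sampled point removes no mass. Our quadratic form is
$$
 Q=E\sum_{i\ne0}p_0\,p_i\,\frac{X_{(i)}}{S}\,(\beta_0-\beta_i)^2\,.
$$
Let $\sigma$ be the size-biased mean measure of the steps and their rates, that is
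\begin{equation}\label{e:sigma}
 \int\psi(\xi,\beta)\,\sigma(d\xi,d\beta)=\eta\,\psi(0,0)+\int E\big[wh\,\psi(wh,u)\big]\,\Pi(dw)\,.
\end{equation}
By \eqref{e:Palm},
$$
 E\sum_{i\ne0}\xi_i\,\Phi(\beta_i,X,X_{(i)})=\int E\,\Phi(\beta,X+\xi,X)\,\sigma(d\xi,d\beta)\,.
$$
The pair $(\xi_0,\beta_0)$ is independent of the other steps and their rates. Therefore
\begin{equation}\label{e:PalmQ}
 \dot\kappa_\eta=E\int\frac{\xi_0\,(\beta_0-\beta)}{(\xi_0+X+\xi)^2}\,\sigma(d\xi,d\beta)\,,\qquad
 Q=E\int\frac{\xi_0X\,(\beta_0-\beta)^2}{(\xi_0+X+\xi)^3}\,\sigma(d\xi,d\beta)\,.
\end{equation}

The first half of the next proof is a quantitative form of the concavity of the Bethe entropy, due to Vontobel~\cite{Vo}. The auxiliary variable $s$ in the second half is a familiar device for normalized Poisson measures, cf.\ James et al.~\cite{JLP}.

\begin{theorem}\label{thm_upper}
For all $\eta>0$ and all $t$,
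$$
 0\le Q\le\dot\kappa_\eta\le2\kappa_\eta\,.
$$
\end{theorem}

\begin{proof}
Put
$$
 V=\sum_i\frac{\dot p_i^{\,2}}{p_i}=\sum_{\{i,j\}}p_ip_j(\beta_i-\beta_j)^2\,,\qquad
 \cE=V-\sum_{k\ge0}\frac{\dot p_k^{\,2}}{1-p_k}\,,
$$
where $\{i,j\}$ runs over unordered pairs of indices, $*$ included. Take the logarithmic derivative of \eqref{e:product}, multiply it by $\dot p_i$ and sum over $i\ge0$. Among the $w_i$ only $w_0=e^t$ depends on $t$, so
$$
 \cE-\frac{\dot p_*^{\,2}}{p_*}=\dot p_0+\sum_{i\ge0}\dot p_i\,\frac{d}{dt}\big(\log g+\log\hat g_i\big)\,.
$$
By \eqref{e:sym}, the terms with $g$ and with $\hat g_i$ have the same expectation. Also $\sum_{i\ge0}\dot p_i=-\dot p_*$, and $\dot g/g=\dot p_*/p_*$ because $p_*=\eta g$. The right hand side thus has expectation $\dot\kappa_\eta-2E[\dot p_*^{\,2}/p_*]$, and we obtain
\begin{equation}\label{e:energy}
 \dot\kappa_\eta=E\,\cE+E\big[\dot p_*^{\,2}/p_*\big]\ge E\,\cE\,.
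\end{equation}

For each $k$ we have $p_k\sum_jp_j(\beta_k-\beta_j)^2=p_kV+\dot p_k^{\,2}/p_k$, and so
$$
 \sum_{\{i,j\}\not\ni k}p_ip_j(\beta_i-\beta_j)^2=(1-p_k)V-\frac{\dot p_k^{\,2}}{p_k}\,.
$$
Multiplying by $p_k/(1-p_k)$ and summing over $k\ge0$ yields
$$
 \cE=p_*V+\sum_{k\ge0}\frac{p_k}{1-p_k}\sum_{\{i,j\}\not\ni k}p_ip_j(\beta_i-\beta_j)^2\,.
$$
All terms on the right are nonnegative, and we keep only the pairs $\{0,i\}$. The coefficient of $p_0p_i(\beta_0-\beta_i)^2$ is at least $p_*+\sum_{k\ge1,\,k\ne i}p_k=X_{(i)}/S$. Hence $E\,\cE\ge Q$, and \eqref{e:energy} gives $Q\le\dot\kappa_\eta$.

Next define $\varphi$ by $Ee^{-sX}=e^{-\varphi(s)}$, $s>0$. Since $X-\eta$ is a sum of Poisson points,
$$
 \varphi'(s)=\int e^{-s\xi}\,\sigma(d\xi,d\beta)\in(0,\infty)\,,\qquad
 E\big[Xe^{-sX}\big]=\varphi'(s)e^{-\varphi(s)}\,.
$$
Consider the measure
$$
 dm=\xi_0\,e^{-s(\xi_0+\xi)-\varphi(s)}\,ds\;P(d\xi_0,d\beta_0)\;\sigma(d\xi,d\beta)\,.
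$$
Insert $b^{-k}=\int_0^\infty s^{k-1}e^{-sb}\,ds/(k-1)!$ into \eqref{e:PalmQ} and into $\kappa_\eta=E[\xi_0/(\xi_0+X)]$, and integrate out $X$. This gives
$$
 \dot\kappa_\eta=\int s\,(\beta_0-\beta)\,dm\,,\qquad
 2Q=\int s^2\varphi'(s)(\beta_0-\beta)^2\,dm\,,\qquad
 \kappa_\eta=\int\frac{dm}{\varphi'(s)}\,.
$$
The first integral converges absolutely, since $\int s\,dm=E[p_0(1-p_0)]$. By the Cauchy--Schwarz inequality, $\dot\kappa_\eta^{\,2}\le2Q\kappa_\eta\le2\dot\kappa_\eta\kappa_\eta$.
\end{proof}

A lower bound on $\dot\kappa_\eta$ requires that $X$ does not escape to infinity as $\eta\to0$. This is shown in lemma~\ref{lem_tight} in the Appendix.

\begin{theorem}\label{thm_lower}
Let $t_1<t_2$, and suppose that $\limsup_{\eta\to0}\kappa_\eta(t_2)<1$. Then there is $c>0$ such that $\dot\kappa_\eta\ge c$ on $[t_1,t_2]$ for all sufficiently small $\eta$.
\end{theorem}

\begin{proof}
All constants in this proof are positive and independent of $t\in[t_1,t_2]$ and of small $\eta$. By theorem~\ref{thm_upper}, $\kappa_\eta$ is nondecreasing, so $1-\kappa_\eta(t)\ge5\delta$ for some $\delta>0$. On the other hand, for every $K>1$,
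$$
 1-\kappa_\eta(t)=E\,\frac{XY}{r^2+XY}\le2P(X\ge1/K)+(Kr)^{-2}\,.
$$
By lemma~\ref{lem_tight} we can fix $K$ so that $(Kr)^{-2}\le\delta$ and $P(X>K)\le\delta$. With $I=[1/K,K]$, this gives
\begin{equation}\label{e:bulk}
 P(X\in I)\ge\delta\,.
\end{equation}

Fix $b>1$ with $\Pi[1/b,b]>0$, and put
$$
 Q_0=E\Big[\ind_{\{Y\in I\}}\int_{\xi\le bK}(1-y-\beta)^2\,\sigma(d\xi,d\beta)\Big]\,.
$$
When $X,Y\in I$ and $\xi\le bK$, the factor $\xi_0X/(\xi_0+X+\xi)^3$ in \eqref{e:PalmQ} is bounded below. Since $X$ is independent of $(Y,y)$, \eqref{e:bulk} shows that $Q_0\le C_1Q$. We draw two estimates from $Q_0$.

First, by \eqref{e:derivs} and Jensen's inequality, $X(1-y-x)^2\le\sum_{i\ne0}\xi_i(1-y-\beta_i)^2$. If $X\in I$, none of the steps in this sum exceeds $K$. Consequently
\begin{equation}\label{e:estA}
 E\big[(1-x-y)^2;\,X,Y\in I\big]\le KQ_0\,.
\end{equation}

Second, take an independent copy of the tree, mark its variables by primes, and let $G=\{Y,X',Y'\in I\}$. On $G$ we have $1/(K+Kr^2)\le h'\le K$. Restricting the integral in \eqref{e:sigma} to $w\in[1/b,b]$, we get
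\begin{equation}\label{e:estB}
 E\big[(1-y-u')^2;\,G\big]\le C_2Q_0\,.
\end{equation}

The two quantities just estimated cannot both be small. Indeed, by \eqref{e:derivs},
$$
 (1-y-u')-p_0'\,(1-x'-y')=1+y'-y\,.
$$
The pairs $(Y,y)$ and $(Y',y')$ are iid and independent of $X'$, so $E[y'-y;G]=0$. Taking expectations on $G$ and using \eqref{e:bulk}, \eqref{e:estA} and \eqref{e:estB}, we obtain
$$
 \delta^3\le P(G)\le\sqrt{C_2Q_0}+\sqrt{KQ_0}\,.
$$
Thus $Q_0$ is bounded below, and so is $\dot\kappa_\eta\ge Q\ge Q_0/C_1$.
\end{proof}

\section{Main theorem}\label{Sec:main}

The bounds of the previous section are uniform in $\eta$, and therefore pass to the spectral law. The upper bound rules out a singular part away from the origin. The lower bound rules out holes and empty annuli.

\begin{theorem}\label{thm_main}
Suppose that $(A_n)$ satisfies \eqref{e:hyp1} and \eqref{e:hyp2} and has a Girko limit $\mu$. Let $F(r)=\mu\{|z|\le r\}$, and let $R\in[0,\infty]$ be the supremum of $|z|$ over the support of $\mu$. Then
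$$
 \mu(dz)=\mu\{0\}\,\delta_0(dz)+f(|z|)\,dz\,,
$$
where $dz$ is Lebesgue measure on $\C$, and the function $f$ satisfies
\begin{equation}\label{e:bounds}
 f(r)\le\frac{2F(r)}{\pi r^2}\quad\mbox{for } r>0\,,\qquad
 \inf_{r_1\le r\le r_2}f(r)>0\quad\mbox{for } 0<r_1<r_2<R\,.
\end{equation}
In particular, the support of $\mu$ is $\{z\in\C:|z|\le R\}$.

For every $d>1$ these conclusions hold for $\mu_d$, with $R=\sqrt d$. Moreover, as $r\uparrow\sqrt d$,
\begin{equation}\label{e:edge}
 \mu_d\{|z|>r\}=\frac{d-1}{d^2}\,(d-r^2)+O\big((d-r^2)^2\big)\,.
\end{equation}
\end{theorem}

\begin{proof}
Write $\kappa(t)=F(e^{t/2})$. By rotation invariance, for $|z|^2=e^t$ the left hand side of \eqref{e:Girko} equals
$$
 U(t)=\int\max\big(t,\log|\lambda|^2\big)\,\mu(d\lambda)\,,
$$
and $U(t_2)-U(t_1)=\int_{t_1}^{t_2}\kappa(t)\,dt$. By Fubini's theorem there is a ray from the origin on which \eqref{e:Girko} holds almost everywhere. Theorem~\ref{thm_tree}(ii), applied on this ray, gives
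$$
 \lim_{\eta\to0}\int_{t_1}^{t_2}\kappa_\eta(t)\,dt=\int_{t_1}^{t_2}\kappa(t)\,dt
$$
for almost all $t_1<t_2$. By theorem~\ref{thm_upper}, the functions $\kappa_\eta$ take values in $[0,1]$ and are Lipschitz with constant 2. Each of their locally uniform limit points as $\eta\to0$ agrees with $\kappa$ almost everywhere, hence everywhere, because $\kappa$ is right continuous. Therefore
\begin{equation}\label{e:kappaconv}
 \kappa_\eta(t)\to\kappa(t)\quad\mbox{for all } t\,,\quad\mbox{as }\eta\to0\,.
\end{equation}

It follows that $\kappa$ is Lipschitz, with $\dot\kappa\le2\kappa$ almost everywhere. Since $\mu$ is rotation invariant, it has the density $f(r)=\dot\kappa(\log r^2)/(\pi r^2)$ on $\C\setminus\{0\}$. If $0<r_1<r_2<R$, then $F(r_2)<1$. By \eqref{e:kappaconv}, theorem~\ref{thm_lower} applies on the interval $[\log r_1^2,\log r_2^2]$, and so $\dot\kappa\ge c>0$ almost everywhere on it. After changing $f$ on a null set, we obtain \eqref{e:bounds}.

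By theorem~\ref{thm_SSS} all of this applies to $\mu_d$. Finally, \eqref{e:kappaconv} and lemma~\ref{lem_edge} show that $F(r)=1$ for $r>\sqrt d$ and that \eqref{e:edge} holds. This also recovers the value $R=\sqrt d$ found in~\cite{CZ}.
\end{proof}

\begin{remark}
Bordenave et al.~\cite{BCC} treat iid entries with a power tail of index in $(0,2)$ and a bounded density. Under their assumptions the eigenvalue distribution converges to the Girko limit, which has a continuous density and unbounded support. Theorem~\ref{thm_main} shows that this density is positive at every $z\neq0$. For a general $\Pi$ we do not prove that the eigenvalue distribution converges.
\end{remark}

\begin{remark}
By \eqref{e:edge}, the mean density of $\mu_d$ in a thin annulus at the edge tends to $(d-1)/(\pi d^2)$. Letting $d\to\infty$, we see that the constant 2 in \eqref{e:bounds} cannot be replaced by a universal constant smaller than 1. Our argument does not show that $f$ is continuous, and it does not decide whether $f$ is bounded near the origin.
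\end{remark}

We now return to the matrices. The second part of the following corollary gives the atom of $\mu_d$ a combinatorial meaning. Denote by $\gamma_n$ the largest number of vertices that can be covered by vertex-disjoint directed cycles, loops included, in the digraph with adjacency matrix $A_n$. Denote by $m_n$ the algebraic multiplicity of the eigenvalue 0.

\begin{corollary}
Let $d>1$, and let the entries of $A_n$ be iid Bernoulli$(d/n)$. Then the spectrum of $A_n$ converges in probability, in the Hausdorff distance, to $\{|z|\le\sqrt d\}\cup\{d\}$. Moreover, both $m_n/n$ and $1-\gamma_n/n$ converge in probability to $\mu_d\{0\}$.
\end{corollary}

\begin{proof}
Cover $\{|z|\le\sqrt d\}$ by finitely many open discs of radius $\vep$ centred in it. By theorem~\ref{thm_main} each has positive mass under $\mu_d$. By theorem~\ref{thm_SSS}, with probability tending to one each contains an eigenvalue. Together with \eqref{e:Coste}, this proves the first statement.

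In the expansion of $\det(z-A_n)$, a family of disjoint cycles covering $k$ vertices contributes $\pm z^{n-k}$. Hence $n-\gamma_n\le m_n$. Since $\{0\}$ is closed, theorem~\ref{thm_SSS} gives $P(m_n/n>\mu_d\{0\}+\vep)\to0$ for every $\vep>0$. As these variables are bounded, it suffices to prove that
$$
 a:=\liminf_{n\to\infty}E(1-\gamma_n/n)\ge\mu_d\{0\}\,.
$$

Multiply the entries of $A_n$ by independent phases, uniform on the unit circle. The new matrix $\tilde A_n$ satisfies \eqref{e:hyp1} and \eqref{e:hyp2} with the same $\Pi$, and we write $\tilde\ell_n$ for its function $\ell_n$. Given $A_n$, the determinant of $r-\tilde A_n$ is a polynomial of degree at most one in each phase, and one of its coefficients has modulus $r^{n-\gamma_n}$. The mean of $\log|b_0+b_1\zeta|$ over $|\zeta|=1$ is $\log\max(|b_0|,|b_1|)$. By induction on the number of variables, the mean logarithm of the modulus of such a polynomial is at least the logarithm of the modulus of any coefficient, an inequality of Mahler~\cite{Ma}. Thus $\tilde\ell_n(r,\eta)\ge t\,E(1-\gamma_n/n)$.

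By Jensen's inequality, $\tilde\ell_n(1,\eta)\le\log(\eta^2+1+d)$. For $t<0$, theorem~\ref{thm_tree}(ii) and \eqref{e:kappaconv} now give
$$
 |t|\,\mu_d\{0\}\le\int_t^0\kappa(s)\,ds\le\log(1+d)+|t|\,a\,.
$$
Divide by $|t|$ and let $t\to-\infty$.
\end{proof}

\section{Appendix}

\begin{proof} (of theorem~\ref{thm_tree})
We begin with uniqueness, by a symmetry argument of the kind used by Salez~\cite{Sa13}. Fix $r$. In \eqref{e:rec}, $h_v$ increases with $X_v$, decreases with $Y_v$, and never exceeds $1/\eta$. Let the values $L$ generations below $v$ range over $[0,1/\eta]$. The resulting values of $h_v$ fill an interval, which shrinks as $L\to\infty$ to an interval $[\ul h_v,\ol h_v]$. Every solution lies in these intervals. Define $\ul X,\ol X,\ul Y,\ol Y$ by inserting $\ul h_c$ or $\ol h_c$ into \eqref{e:rec}. The pairs $(\ul X,\ol X)$ and $(\ul Y,\ol Y)$ are iid, and by dominated convergence
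$$
 \ol h=\frac1{\ul Y+r^2/\ol X}\,,\qquad \ul h=\frac1{\ol Y+r^2/\ul X}\,.
$$
In particular $1/(\ol X+r^2/\ul Y)$ has the law of $\ul h$. Take expectations in the identity
$$
 1=\frac{\eta+r^2/\ul Y+\sum_{i\ge1}w_i\ol h_i}{\ol X+r^2/\ul Y}\,.
$$
With primes denoting independent copies, \eqref{e:Palm} gives
$$
 1=\eta\,E\ul h+E\,\frac{r^2}{r^2+\ol X\,\ul Y}+\int E\,\frac{w\,\ol h\,\ul h'}{1+w\,\ol h\,\ul h'}\,\Pi(dw)\,.
$$
The same identity holds with upper and lower bars exchanged, and the exchange does not alter the last two terms. Hence $E\ul h=E\ol h$, so a.s.\ $\ul h_v=\ol h_v$ for all $v$. This proves existence and uniqueness, and shows that $h_v$ is a fixed function of the tree of descendants of $v$.

Next we truncate. Choose $\vep_k\downarrow0$ such that $\Pi$ does not charge the endpoints of $J_k=(\vep_k,1/\vep_k)$. Let $D_k$ be Poisson with mean $2\Pi(J_k)$, and choose integers $K_k$ with
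\begin{equation}\label{e:trunc}
 \big(1+\Pi(J_k)\big)\,P(D_k\ge K_k)\le2^{-k}\,.
\end{equation}
In the $k$th truncation we first set to zero all weights outside $J_k$. We then set to zero all weights at vertices which still have more than $K_k$ edges of nonzero weight. By the Borel--Cantelli lemma, a.s.\ each edge keeps its weight for all large $k$.

Replace each vertex $v$ of the truncated tree by two nodes $v^X$ and $v^Y$, joined by an edge of weight $r$. For a child $c$ of $v$, join $c^Y$ by an edge of weight $\sqrt{w_c}$ to $v^X$ if $c\in\cX(v)$, and to $v^Y$ if $c\in\cY(v)$. Let $H_v$ be the weighted adjacency operator on the nodes coming from $v$ and its descendants. It is bounded and self-adjoint, and it is an affine function of $r$ with $\|\partial_rH_v\|=1$. Put $G_v=(H_v-\im\eta)^{-1}$. The graph is bipartite, so $G_v(v^Y,v^Y)=\im h_v^k$ with $h_v^k\in[0,1/\eta]$. By Schur's complement formula the $h_v^k$ solve \eqref{e:rec} with the truncated weights, and at the root $o$
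\begin{equation}\label{e:offdiag}
 G_o(o^X,o^Y)=\frac{r}{r^2+X^kY^k}\,.
\end{equation}
Furthermore,
$$
 |\partial_rh_v^k|\le\|G_v\delta_{v^Y}\|^2=\frac{\operatorname{Im}G_v(v^Y,v^Y)}{\eta}=\frac{h_v^k}{\eta}\,,
$$
and $h_v^k$ extends analytically to the strip $|\operatorname{Im}r|<\eta/2$, where it is bounded by $2/\eta$.

By dominated convergence, every limit point of $(h_v^k)_v$ as $k\to\infty$ solves \eqref{e:rec}. So a.s.\ $h_v^k\to h_v$ for all $v$ and all rational $r>0$. By Vitali's theorem the $h_v^k$ converge on the whole strip, together with their derivatives. The limit solves \eqref{e:rec} for all $r>0$, and it is positive because $X_v\ge\eta$ and $Y_v<\infty$. Since $\partial_t=(r/2)\partial_r$, this proves (i).

For (ii), let $z=re^{\im\theta}$ and
$$
 H^{(n)}=\begin{pmatrix}0&A_n-z\\ (A_n-z)^*&0\end{pmatrix}\,.
$$
Then $\ell_n(z,\eta)=n^{-1}E\log|\det(H^{(n)}-\im\eta)|$, so that
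\begin{equation}\label{e:trace}
 \partial_t\,\ell_n(z,\eta)=\frac r{2n}\,E\operatorname{Re}\operatorname{tr}\big[(H^{(n)}-\im\eta)^{-1}\partial_rH^{(n)}\big]\,.
\end{equation}
This is bounded in absolute value by $r/\eta$. It is therefore enough to show that it tends to $\kappa_\eta(t)$ for each $t$.

View $A_n$ as a digraph whose edge weights are the squared moduli of the entries, and apply the $k$th truncation to it. By \eqref{e:hyp1}, \eqref{e:hyp2} and \eqref{e:trunc}, there are $\delta_k\to0$ such that for large $n$ the removed part splits into two matrices as follows. The small entries form a matrix whose squared Hilbert--Schmidt norm has mean at most $n\delta_k$. The other removed entries have mean number at most $n\delta_k$, and so form a matrix of mean rank at most $n\delta_k$. By the resolvent identity, the truncation changes \eqref{e:trace} by $O(\sqrt{\delta_k}+\delta_k)$, with a constant depending only on $r$ and $\eta$.

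Now fix $k$ and explore the truncated digraph to a fixed depth from the vertex 1. By \eqref{e:hyp1}, the weights in $J_k$ found in each new row or column converge to independent Poisson processes with mean measure $\Pi|_{J_k}$. The probability of meeting a vertex twice tends to zero. Hence the graph of $H^{(n)}$, weighted by the moduli of its entries, converges locally in distribution to the graph of $H_o$. The two nodes of a vertex correspond to its row and its column, and $c^Y$ is the node through which $c$ is reached.

On a tree, the phases of the entries can be removed by conjugating with a diagonal unitary matrix. This leaves the diagonal entries of $q(H^{(n)})\,\partial_rH^{(n)}$ unchanged for every polynomial $q$. For fixed $k$ the operators are uniformly bounded, so their resolvents are uniformly approximated by polynomials. By exchangeability of the vertices and \eqref{e:offdiag}, the truncated version of \eqref{e:trace} tends to $E[r^2/(r^2+X^kY^k)]$. This in turn tends to $\kappa_\eta(t)$ as $k\to\infty$.
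\end{proof}

The following lemma uses the symmetry of the partition once more, this time without derivatives.

\begin{lemma}\label{lem_tight}
For $0<\eta\le1$ and $K\ge\max(1,r)$,
$$
 P(X>2K+1)^3\le\frac{8\,\big(E\log(1+W)+2+|t|\big)}{\log(1+K^2/r^2)}\,.
$$
\end{lemma}

\begin{proof}
Let $q=\sum_{i\ge1}p_i=1-p_0-\eta g$ and $W=\sum_{i\ge1}w_i$. Consider the nonnegative variable
$$
 D=\sum_{i\ge1}p_i\log\frac{1-p_i}{p_0}=\sum_{i\ge1}p_i\log\Big(1+\frac{X_{(i)}Y}{r^2}\Big)\,.
$$
By \eqref{e:product},
\begin{equation}\label{e:D}
 D=\sum_{i\ge1}p_i\log\frac{w_i}{p_i}+\sum_{i\ge1}p_i\log(g\hat g_i)-q\log p_0\,.
\end{equation}
By Jensen's inequality the first sum, if it is not empty, is at most $q\log(W/q)\le\log(1+W)+1/e$. Since $\eta\le X\le\eta+W/\eta$ and $Y$ has the law of $X$, the variables $\log g$, $\log h$ and $\log p_0$ are integrable by \eqref{e:logW}. So both parts of \eqref{e:sym} apply, and the second sum in \eqref{e:D} has expectation
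$$
 2E[q\log g]=E\big[(1-p_0)\log(gh)\big]-2\eta\,E[g\log g]\,.
$$
The last term, with its sign, is at most $2/e$. Also $gh\le p_0/r^2$ by \eqref{e:product}, and $q\le1-p_0$, so that $(1-p_0)\log(gh)-q\log p_0\le|t|$. Altogether,
$$
 ED\le E\log(1+W)+2+|t|\,.
$$

Let $\delta=P(X>2K+1)$. Split the steps $\xi_i$, $i\ge1$, into two groups by fair coins. The sums $X_1$ and $X_2$ of the groups are iid and $X=\eta+X_1+X_2$, so $P(X_1>K)\ge\delta/2$. The event $\{X_1,X_2,Y>K\}$ thus has probability at least $\delta^3/4$. On it, $X_{(i)}>K$ for all $i\ge1$, and $q\ge2K/(2K+1+r^2/K)\ge1/2$. Hence $ED\ge(\delta^3/8)\log(1+K^2/r^2)$.
\end{proof}

Our last lemma treats the edge in the Bernoulli case.

\begin{lemma}\label{lem_edge}
Let $\Pi=d\,\delta_1$ with $d>1$. If $r^2>d$, then $\kappa_\eta(t)\to1$ as $\eta\to0$. If $\vep=d-r^2>0$ is small and $\eta\le\vep^3$, then
$$
 1-\kappa_\eta(t)=\frac{d-1}{d^2}\,\vep+O(\vep^2)\,,
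$$
with a constant depending only on $d$.
\end{lemma}

\begin{proof}
Write $\rho=r^2$ and $M_k=EX^k$. These moments are finite because $h\le1/\eta$. Since $X-\eta$ is compound Poisson,
\begin{equation}\label{e:moments}
 M_1=\eta+d\,Eh\,,\qquad M_2=M_1^2+d\,Eh^2\,,\qquad M_3=M_1^3+3dM_1Eh^2+d\,Eh^3\,.
\end{equation}
We also have
\begin{equation}\label{e:expand}
 h=\frac{Xp_0}{\rho}\le\frac X\rho\,,\qquad
 0\le\frac{XY}\rho-(1-p_0)\le\frac{(XY)^2}{\rho^2}\,.
\end{equation}
If $\rho>d$, then $M_1\le\eta/(1-d/\rho)$, and $1-\kappa_\eta\le M_1^2/\rho\to0$.

Now let $d^{3/4}\le\rho<d$, and let $c,C$ denote positive constants depending only on $d$. The numbers $d/\rho^2$ and $d/\rho^3$ are at most $d^{-1/2}<1$. So \eqref{e:moments} and \eqref{e:expand} give $M_2\le CM_1^2$ and $M_3\le CM_1^3$. The first equation in \eqref{e:moments} can be rewritten as
\begin{equation}\label{e:balance}
 \frac{E[X(1-p_0)]}{M_1}=\frac\vep d+\frac{\rho\,\eta}{d\,M_1}\,.
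\end{equation}
Its left hand side is at most $M_2/\rho\le CM_1^2$. Hence $M_1^2\ge c\,\vep$, and the last term in \eqref{e:balance} is $O(\vep^2)$. By the Paley--Zygmund inequality, $P(X\ge M_1/2)\ge c$. As $X$ and $Y$ are iid, the left hand side of \eqref{e:balance} is at least $c\min(M_1^2,1)$. For small $\vep$ it follows that $M_1^2\le C\vep$.

By \eqref{e:expand}, the left hand side of \eqref{e:balance} equals $M_2/\rho+O(M_3M_2/M_1)$, and therefore $M_2=\vep+O(\vep^2)$. Similarly $\rho^2Eh^2=M_2+O(M_3M_1)$, so \eqref{e:moments} gives
$$
 M_1^2=(1-d/\rho^2)M_2+O(\vep^2)=(1-1/d)\,\vep+O(\vep^2)\,.
$$
Finally $1-\kappa_\eta=M_1^2/\rho+O(M_2^2)$ by \eqref{e:expand}, and the claim follows.
\end{proof}

\end{document}
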